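\documentclass[a4paper,11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\X}{\mathcal X}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\title{Ergodicity of the mapping class group\\ below the Milnor--Wood bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple Lie group of Hermitian type and $\Sigma$ a closed surface of genus at least three. The mapping class group is known to act properly on the flat $G$-bundles of maximal Toledo invariant. We show that for every other integral Toledo invariant it acts ergodically on a non-empty open set. This covers all non-maximal topological types for $Sp(2n,\R)$, $SU(p,q)$, $PU(p,p)$ and every group of tube type, including the nearly maximal ones, in which no simple closed curve has trivial holonomy. For $Sp(4,\R)$ we obtain a global statement: up to measure zero, the representations with an elliptic non-separating curve form a finite union of open ergodic components.
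\end{abstract}

\section{Overview and statement of results}

Hitchin \cite{Hi} described the components of the moduli space of flat $SL(2,\R)$-bundles on a compact Riemann surface $\Sigma$ in terms of divisors. Schaposnik \cite{Sc} recovered these components from the monodromy of the Hitchin fibration, and introduced spectral data for other real forms. For $U(p,p)$ the data are a curve, a line bundle on it and a divisor $D$, and the Toledo invariant is $2p(g-1)-\deg D$. Spectral data depend on the complex structure of $\Sigma$, whereas the flat bundle does not. Moving the complex structure around a loop thus gives a second, non-abelian monodromy, namely the action of the mapping class group $\Gamma$ on the character variety. One would like to know what this monodromy preserves beyond the topological type.

For compact groups it preserves nothing else, since it is ergodic on each component, by Goldman \cite{Go97} and Pickrell and Xia \cite{PX}. For $PSL(2,\R)$ the action is proper when the Euler number is extremal, and Goldman \cite{Go06} conjectured that it is ergodic otherwise. March\'e and Wolff \cite{MW} proved, for $g\ge3$, that it is ergodic on the set of representations of a given Euler number with a non-hyperbolic simple closed curve. Recently Lin \cite{Lin} and Wan \cite{Wan} deduced the conjecture for Euler number $0$ and for $0<|e|\le g-1$ respectively.

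For larger non-compact groups, the published work on closed surfaces that we know of concerns properness (see the survey \cite{CMS}). The action is proper on maximal representations \cite{Wi,La,HS}, on Anosov representations \cite{GW}, and on some larger sets \cite{TW,RA}. There are non-maximal Anosov representations \cite{GKL,Zh}, so Goldman's conjecture does not extend to whole components. What can be asked in general is whether each non-maximal topological type contains an \emph{ergodic open set}, by which we mean a non-empty invariant open set on which $\Gamma$ acts ergodically.

This paper answers that question for integral Toledo invariants. Throughout, $\Sigma$ has genus $g\geq3$. We write $\X_d$ for the manifold of classes of good representations of topological type $d\in\pi_1(G)$, defined in Section \ref{s:back}. For $G$ Hermitian of real rank $r$, the Toledo invariant $\tau(d)$ is normalised so that the Milnor--Wood inequality reads $|\tau(d)|\le r(2g-2)$. Our main result is the following.

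\medskip\noindent\textbf{Theorem \ref{main}.} \emph{Let $G$ be of Hermitian type. If $\tau(d)$ is an integer and $|\tau(d)|<r(2g-2)$, then $\X_d$ contains an ergodic open set.}
\medskip

Integrality is automatic if $G$ is of tube type or its complexification is simply connected. For these groups the action is therefore proper at the Milnor--Wood bound, and has an ergodic open set for every topological type below it (Corollary \ref{dich}).

The difficulty lies near the bound. A representation which kills a simple closed curve factors through a free product of smaller surface groups, and so has $|\tau|\le r(2g-4)$. Beyond this value one cannot pinch a curve, and one cannot deform to a compact subgroup. We shall work instead with direct images of rank one local systems of hyperbolic planes from a cyclic cover of degree $r$. These have elliptic simple closed curves even when $|\tau|=r(2g-2)-1$.

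In Section \ref{s:curves} we show that the curves meeting a fixed curve once detect all infinitesimal deformations of a generic representation. From this we derive in Section \ref{s:crit} a criterion for ergodicity, which asks that finitely many cosets of a compact torus contain elliptic elements. In Section \ref{s:herm} we verify the criterion for Hermitian groups by a winding number argument. In Section \ref{s:sp4} we show that for $Sp(4,\R)$ the condition on cosets always holds. This gives an analogue in rank two of the theorem of March\'e and Wolff.

\medskip\noindent\textbf{Theorem \ref{sp4}.} \emph{Let $G=Sp(4,\R)$ or $SO_0(2,3)$, and let $d$ be non-maximal. The set of points of $\X_d$ which send some non-separating simple closed curve to an elliptic element is, up to measure zero, a non-empty finite union of ergodic open sets.}
\medskip

Section \ref{s:appl} gives applications, and Section \ref{s:further} lists the cases which we do not settle.

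Several of our tools have precedents. The passage from Dehn twists to Hamiltonian flows is due to Goldman, and we follow Goldman and Xia \cite{Go97,GX}. Twisting along one elliptic curve to make another elliptic is the mechanism of \cite{Go03,MW} in rank one. Infinitesimal rigidity by simple curves was proved for Hitchin representations in \cite{BCL}. Induction from finite covers was used in \cite{TW} to enlarge domains of discontinuity, and the deformation in Proposition \ref{flex} is of the kind studied by Kim and Pansu \cite{KP}.

\section{Character varieties for real forms}\label{s:back}

In this section we fix notation and recall the results needed later. Let $G^c$ be a connected complex Lie group with simple Lie algebra, and $G$ the identity component of a non-compact real form. Let $H\subset G$ be a maximal compact subgroup, $\g=\h\oplus\m$ the Cartan decomposition and $B$ the Killing form. We assume throughout that $H$ has the same rank as $G^c$. This holds for all Hermitian groups, and also for $Sp(2p,2q)$.

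\subsection{The moduli spaces}

Write
\[\pi=\pi_1(\Sigma)=\Big\langle a_1,b_1,\dots,a_g,b_g\ \Big|\ \prod_j[a_j,b_j]\Big\rangle,\qquad a=a_1,\quad b=b_1,\]
and let $\bar\pi$ be the surface group of genus $g-1$ obtained by killing $a$ and $b$. Given $\rho:\pi\to G$, lift the images of the generators to the universal cover $\widetilde G$. The product of commutators is then an element $d\in\pi_1(G)$, the \emph{topological type} of $\rho$. We denote by $R_d$ the space of representations of type $d$, and by $R^c_d$ the variety of representations into $G^c$ whose type is the image of $d$. By a theorem of Li \cite{Li}, valid for every connected semisimple $G^c$, the variety $R_d^c$ is irreducible.

We call $\rho$ \emph{smooth} if its centraliser in $\g$ is zero. Near such a point $R^c_d$ is a complex manifold and $R_d$ is a real form of it, with tangent space the cocycles $Z^1(\pi,\g)$ \cite{Go84}. A representation of a finitely generated group is \emph{good} if its image lies in no proper parabolic subgroup of $G^c$ and its centraliser is the centre. This condition is Zariski open \cite{JM}, and it holds when the image is Zariski dense.

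The conjugacy classes of good representations in $R_d$ form an analytic manifold $\X_d$ with tangent spaces $H^1(\pi,\g)$. It carries Goldman's symplectic form \cite{Go84}, which $\Gamma$ preserves. Measure-theoretic statements refer to the symplectic volume.

A compact connected semisimple group $L$ has a dense subgroup with two generators, and each of its elements is a commutator \cite{Got}. Hence any $y\in L$ can be written as
\begin{equation}\label{goto}
y=[x_2,y_2][x_3,y_3],\qquad\text{with $\langle x_2,y_2\rangle$ dense in $L$.}
\end{equation}
Applying this to the universal cover of a maximal compact subgroup of $G^c$, we see that $\bar\pi$ has Zariski dense representations into $G^c$ of every topological type.

\begin{lemma}\label{generic}
\begin{enumerate}
\item[(i)] A non-empty Zariski open subset of $R^c_d$ meets the smooth part of $R_d$ in an open dense set of full measure.
\item[(ii)] Let $\gamma$ be a non-separating simple closed curve. The map $R^c_d\to G^c$, $\rho\mapsto\rho(\gamma)$, is onto. The representations whose restriction to the complement of $\gamma$ is good form a non-empty Zariski open set.
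\end{enumerate}
The same holds for any connected real form of a connected semisimple group.
\end{lemma}

\begin{proof}
Since $R_d^c$ is irreducible, every non-empty open subset of the smooth part of $R_d$ is Zariski dense in it. This gives (i). For (ii) we may take $\gamma=b$. Choose a Zariski dense representation of $\bar\pi$ of the given type, put $\rho(a)=1$, and let $\rho(b)$ be arbitrary.
\end{proof}

\subsection{Elliptic elements}

\begin{definition}
An element $x\in G$ is \emph{elliptic} if it fixes a point of $G/H$, and \emph{strictly elliptic} if it fixes exactly one. An element of $G^c$ is \emph{regular} if its centraliser is a maximal torus.
\end{definition}

An element $k\in H$ is strictly elliptic precisely when $\Ad k$ fixes no non-zero vector of $\m$. By the implicit function theorem, strict ellipticity is an open condition and the fixed point varies continuously. If a power of $x$ is strictly elliptic, so is $x$. A regular elliptic element $x$ is strictly elliptic. Its centraliser in $G$ is a maximal torus of the stabiliser of its fixed point, which we denote by $T_x$.

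By a \emph{class function} we mean the real or imaginary part of a character of $G^c$. For such a function $F$ and $\gamma\in\pi$, put $F_\gamma(\rho)=F(\rho(\gamma))$. If $\rho(\gamma)$ is regular, the differentials of the functions $F_\gamma$ at $\rho$ span the space of linear forms
\begin{equation}\label{forms}
u\longmapsto B(\xi,u(\gamma)),\qquad \xi\in\g\text{ fixed by }\Ad\rho(\gamma),
\end{equation}
on $H^1(\pi,\g)$; see \cite{Go86}.

\section{Curves meeting a given curve once}\label{s:curves}

We shall show here that finitely many simple closed curves, each meeting $a$ once, detect all infinitesimal deformations of a generic representation. The idea is to test this at a complex representation which is trivial on the first handle. Since $R^c_d$ is irreducible, we may do so even when $R_d$ contains no such representation.

Let $S$ be the surface obtained by cutting $\Sigma$ along $a$. Its fundamental group $\pi_S\subset\pi$ is generated by $a$, $bab^{-1}$ and the $a_j,b_j$ with $j\ge2$. Let $\mathcal B$ be the set of elements of the coset $\pi_Sb$ which are represented by simple closed curves. These curves are non-separating.

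\begin{lemma}\label{slide}
For every $v\in\bar\pi$ there is $\beta\in\mathcal B$ such that $\beta a\in\mathcal B$ and the image of $\beta$ in $\pi/\langle\!\langle a\rangle\!\rangle=\bar\pi*\langle b\rangle$ is $vb$.
\end{lemma}

\begin{proof}
In $S$, the curve $b$ is an arc from the boundary circle containing the base point to the other boundary circle. Cap off the second circle by a disc, and slide this disc around a loop. We obtain a diffeomorphism of $S$ fixing the boundary, and hence an automorphism $\varphi$ of $\pi$ with $\varphi(a)=a$ and $\varphi(b)=\tilde vb$, where $\tilde v\in\pi_S$. The image of $\tilde v$ in $\bar\pi$ is the class of the loop, up to inversion, and so may be chosen to be $v$. Put $\beta=\varphi(b)$. Then $\beta a=\varphi(ba)=\tilde v(bab^{-1})b$ also lies in $\mathcal B$.
\end{proof}

\begin{proposition}\label{span}
There are $\beta_1,\dots,\beta_N\in\mathcal B$ and a non-empty Zariski open set $\mathcal W\subset R^c_d$, invariant under conjugation, such that for $\rho\in\mathcal W$:
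\begin{enumerate}
\item[(a)] if $\gamma$ is one of $a,\beta_1,\dots,\beta_N$, then $\rho(\gamma)$ is regular and the restriction of $\rho$ to the complement of $\gamma$ is good;
\item[(b)] the forms \eqref{forms} for $\gamma=\beta_1,\dots,\beta_N$, taken with complex coefficients, have no common zero in $H^1(\pi,\g^c)$ other than $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho_0\in R_d^c$ be the pull-back of a Zariski dense representation $\bar\rho$ of $\bar\pi$. Let $u$ be a cocycle at $\rho_0$ on which the forms \eqref{forms} vanish for every $\beta\in\mathcal B$ with $\rho_0(\beta)$ regular. We claim that $u$ is a coboundary.

Consider $v\in\bar\pi$ such that $\bar\rho(v)^2$ is regular. Then $\bar\rho(v)$ is regular with the same centraliser, whose Lie algebra we denote by $\mathfrak t_v$. The subspaces $\mathfrak t_v$ span $\g^c$, since their span is invariant under a Zariski dense subgroup. Take $\beta$ as in Lemma \ref{slide} and $\xi\in\mathfrak t_v$. We have $\rho_0(\beta)=\rho_0(\beta a)=\bar\rho(v)$, and so
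\[0=B(\xi,u(\beta a)-u(\beta))=B(\xi,\Ad\bar\rho(v)\,u(a))=B(\xi,u(a)).\]
Thus $u(a)=0$, and $u$ descends to $\bar\pi*\langle b\rangle$. Applying the hypothesis to the curves given by $v$ and by $v^2$, we obtain
\[B(\xi,u(v)+u(b))=0,\qquad B(\xi,2u(v)+u(b))=0.\]
It follows that $u(b)=0$ and that $u(v)$ is orthogonal to $\mathfrak t_v$.

Let $L\subset\g^c\rtimes G^c$ be the Zariski closure of the subgroup formed by the pairs $(u(v),\bar\rho(v))$, for $v\in\bar\pi$. It maps onto $G^c$, so $L\cap\g^c$ is an ideal of $\g^c$. The orthogonality just proved is a closed condition on the open set of pairs $(X,x)$ with $x^2$ regular, and it does not hold on all of that set. Hence $L$ is a proper subgroup and $L\cap\g^c=0$. So $L$ is the graph of an algebraic cocycle of $G^c$, which is a coboundary because $G^c$ is semisimple. As $\rho_0$ is trivial and $u$ vanishes on $a$ and $b$, the claim follows.

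Finitely many curves $\beta_1,\dots,\beta_N$ suffice for the claim. On the set of good representations with all $\rho(\beta_i)$ regular, (b) expresses the injectivity of a map of algebraic vector bundles. It is therefore Zariski open, and it holds at $\rho_0$. The conditions in (a) define non-empty Zariski open sets by Lemma \ref{generic}(ii). All these sets intersect, since $R_d^c$ is irreducible.
\end{proof}

For each $d$ we fix such curves $\beta_i$ and such a set $\mathcal W$.

\section{A criterion for ergodicity}\label{s:crit}

The curves $\beta_i$ need not have elliptic holonomy, and we shall not require them to be elliptic simultaneously. It will be enough that each of them becomes elliptic after a suitable twist along $a$.

For $t\in G$ commuting with $\rho(a)$, let $\rho^t$ be obtained from $\rho$ by replacing $\rho(b)$ with $\rho(b)t$. Then $\rho^t$ agrees with $\rho$ on $\pi_S$, and so
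\begin{equation}\label{twist}
\rho^t(\beta)=\rho(\beta)\,t\qquad\text{for }\beta\in\mathcal B.
\end{equation}
The Dehn twist along $a$ corresponds to $t=\rho(a)$.

For a non-separating simple closed curve $\gamma$, let $E_\gamma\subset\X_d$ be the open set on which $\rho(\gamma)$ is regular elliptic and the restriction of $\rho$ to the complement of $\gamma$ is good. Fix $[\rho_1]\in E_a$, let $T=T_{\rho_1(a)}$ have Lie algebra $\mathfrak t$, and write $\rho_1(a)=\exp\theta_1$ with $\theta_1\in\mathfrak t$. Let $V\subset E_a$ be the open set on which $\rho(a)=k\exp(\theta)k^{-1}$ for some $k\in G$ and some $\theta$ in a small ball about $\theta_1$. On $V$, both $\theta$ and the coset $kT$ are analytic functions of $\rho$. For $\eta\in\mathfrak t$ put
\[\Phi_\eta[\rho]=[\rho^{\,k\exp(\eta)k^{-1}}].\]
This is an analytic action of $T$ on $V$. By \cite{Go86} it is Hamiltonian, with moment map a constant multiple of $\theta$.

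\begin{lemma}\label{dehn}
Let $f$ be a bounded $\Gamma$-invariant measurable function on $\X_d$. Then $f\circ\Phi_\eta=f$ almost everywhere on $V$. Moreover, for each non-separating $\gamma$, the Hamiltonian vector fields of the functions $F_\gamma$ annihilate $f$ on $E_\gamma$, in the sense of distributions.
\end{lemma}

\begin{proof}
Let $\psi$ be a non-trivial character of $T$, and $f_\psi$ the corresponding Fourier component of $f|_V$. The Dehn twist commutes with $T$, and acts on each $T$-orbit as the element $\exp\theta$. Hence $f_\psi=\psi(\exp\theta)f_\psi$. By Lemma \ref{generic}, $\psi(\exp\theta)\ne1$ almost everywhere, and so $f_\psi=0$. This proves the first assertion. On $V$ each $F_a$ is a smooth function of $\theta$, which gives the second assertion for $\gamma=a$. Finally, $\Gamma$ acts transitively on non-separating curves.
\end{proof}

\begin{theorem}\label{crit}
Let $\rho\in R_d\cap\mathcal W$ with $\rho(a)$ elliptic. Suppose that each coset $\rho(\beta_i)\,T_{\rho(a)}$ contains a strictly elliptic element. Then $[\rho]$ has a neighbourhood on which every $\Gamma$-invariant measurable function is constant almost everywhere. In particular, $[\rho]$ lies in an ergodic open set.
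\end{theorem}

\begin{proof}
We have $[\rho]\in E_a$, so the maps $\Phi_\eta$ are defined near $[\rho]$. Let
\[\Omega_i=\{\eta\in\mathfrak t\ :\ \Phi_\eta[\rho]\in E_{\beta_i}\}.\]
By \eqref{twist} and the hypothesis, the holonomy of $\Phi_\eta[\rho]$ along $\beta_i$ is strictly elliptic for a non-empty open set of $\eta$. The other conditions defining $E_{\beta_i}$ are Zariski open and hold at $\eta=0$. By analyticity they hold for a dense set of $\eta$. Hence $\Omega_i$ is non-empty and open.

Let $f$ be bounded and invariant, and let $\eta\in\Omega_i$. The map $\Phi_\eta$ is symplectic, preserves $f$, and takes a neighbourhood of $[\rho]$ into $E_{\beta_i}$. By Lemma \ref{dehn}, the Hamiltonian vector fields of the functions
\begin{equation}\label{fns}
F_{\beta_i}\circ\Phi_\eta,\qquad 1\le i\le N,\quad \eta\in\Omega_i,
\end{equation}
annihilate $f$ near $[\rho]$.

Suppose that a tangent vector $u$ at $[\rho]$ is annihilated by the differentials of all the functions \eqref{fns}. The function $\eta\mapsto d(F_{\beta_i}\circ\Phi_\eta)(u)$ is analytic on $\mathfrak t$ and vanishes on $\Omega_i$, so it vanishes at $\eta=0$. Proposition \ref{span}(b) then gives $u=0$.

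Thus finitely many of these vector fields span the tangent bundle on a connected neighbourhood $U$ of $[\rho]$, which does not depend on $f$. So $f$ is constant almost everywhere on $U$, and $\Gamma\cdot U$ is an ergodic open set.
\end{proof}

\begin{remark}
The proof applies equally when the Dehn twists are replaced by non-zero powers. Hence all our existence results hold for every subgroup of finite index in $\Gamma$.
\end{remark}

For non-Hermitian groups, such as $Sp(2p,2q)$, the criterion is easy to verify.

\begin{proposition}\label{nonherm}
If $G$ is not of Hermitian type, then $\X_d$ contains an ergodic open set for every $d$.
\end{proposition}

\begin{proof}
Here $H$ is semisimple. By \eqref{goto}, there is a representation of type $d$ whose image is dense in $H$, and this is a smooth point of $R_d$. The polynomial $\det(\Ad k-1)|_\m$ is not identically zero on $H$, because $H$ has the same rank as $G^c$. By Lemma \ref{generic} for $H$, a small deformation within $H$ makes the holonomies of $a,\beta_1,\dots,\beta_N$ strictly elliptic. A further small deformation within $G$ lies in $\mathcal W$, and Theorem \ref{crit} applies.
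\end{proof}

\section{Hermitian groups and cyclic covers}\label{s:herm}

From now on $G$ is of Hermitian type and has real rank $r$. We shall construct a representation which preserves a maximal polydisc and permutes its factors cyclically, and then apply Theorem \ref{crit} to its deformations.

\subsection{The polydisc}

We first recall some standard structure theory \cite{Mo}. Let $\zeta$ be the central element of $\h$ such that $\ad\zeta=\pm i$ on $\m^\pm$, where $\m^\C=\m^+\oplus\m^-$. Fix a Cartan subalgebra $\mathfrak t\subset\h$ and Harish-Chandra's strongly orthogonal roots $\gamma_1,\dots,\gamma_r$ of $\m^+$. They determine commuting subalgebras $\mathfrak s_j\cong\mathfrak{sl}(2,\R)$. These generate a connected subgroup $P$, whose orbit through the base point of $G/H$ is a polydisc.

Let $\zeta_j\in\mathfrak s_j\cap\mathfrak t$ satisfy $\gamma_j(\zeta_j)=i$, so that $\exp(\theta\zeta_j)$ rotates the $j$-th disc through $\theta$. The centraliser of $P$ in $G$ is contained in $H$. We denote its identity component by $C$ and its Lie algebra by $\mathfrak c$. Put
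\[\zeta_P=\zeta_1+\dots+\zeta_r,\qquad\zeta_C=\zeta-\zeta_P.\]
Then $\zeta_C$ is central in $\mathfrak c$, and it vanishes exactly when $G$ is of tube type. Moore's description of the restricted roots gives the following.
\begin{itemize}
\item There is a splitting $\m^+=\m_1^+\oplus\m_{1/2}^+$. On the two summands $\ad\zeta_P$ acts by $i$ and $i/2$, and $\ad\zeta_C$ acts by $0$ and $i/2$.
\item The eigenvalues of $\ad\zeta_C$ on $\g^c$ lie in $\{0,\pm i/2\}$. The $i/2$-eigenspace is $\mathfrak n=\bigoplus_j\C^2_j\otimes N_j$, where $\C_j^2$ is the standard representation of $\mathfrak s_j$, and $P$ acts trivially on $N_j$.
\end{itemize}

The restricted Weyl group contains an element $w\in H$ which permutes cyclically suitable vectors $A_j\in\mathfrak s_j\cap\m$. Since $w$ commutes with $\ad\zeta$, it acts on $\mathfrak s_1\oplus\dots\oplus\mathfrak s_r$ as the cyclic shift. It normalises $C$ and fixes $\zeta_P$ and $\zeta_C$, and $w^r$ centralises $P$. For $r=1$ we take $w=1$. Writing $\mathfrak z$ for the centre of $\mathfrak c$, we have
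\begin{equation}\label{centre}
\mathfrak z^w=\R\zeta_C.
\end{equation}
Indeed, $\mathfrak z$ is one-dimensional for $\mathfrak{so}^*(4n+2)$ and $\mathfrak e_{6(-14)}$. For $\mathfrak{su}(p,q)$ with $p\le q$ one has $\mathfrak c=\mathfrak s(\mathfrak u(1)^p\oplus\mathfrak u(q-p))$, and $w$ permutes the first $p$ summands. In all other cases $\mathfrak z=0$.

An element $d\in\pi_1(G)\subset\widetilde G$ can be written as $\exp\lambda$ with $\lambda\in\mathfrak t$. Then
\begin{equation}\label{lambda}
\lambda=2\pi\sum_je_j\zeta_j+\lambda_C,\qquad e_j\in\Z,\quad\lambda_C\in\mathfrak c,
\end{equation}
and in our normalisation the Toledo invariant is
\[\tau(d)=\frac{B(\lambda,\zeta)}{2\pi B(\zeta_1,\zeta_1)}=\sum_je_j+\kappa(\lambda),\qquad\kappa(\lambda)=\frac{B(\lambda,\zeta_C)}{2\pi B(\zeta_1,\zeta_1)}.\]
For $PSL(2,\R)$ this is the Euler number. It is an integer in tube type. It is also an integer when $G^c$ is simply connected, since then $\lambda$ lies in the coroot lattice; outside tube type the root system is simply laced, and each coroot has $\tau=0$ or $\pm2$.

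\begin{lemma}\label{integral}
If $\tau(d)\in\Z$, then $\lambda$ can be chosen orthogonal to $\zeta_C$.
\end{lemma}

\begin{proof}
We may assume that $G$ is not of tube type, so that $\g^c$ is simply laced. Some root of $\h$ restricts to $\gamma_1/2$ on the span of the $\zeta_j$. The corresponding vector $\lambda_0$ of the coroot lattice has $\exp\lambda_0=1$ in $\widetilde G$, is orthogonal to $\zeta$, and has $\sum e_j=1$. Thus $\kappa(\lambda_0)=-1$. As $\kappa(\lambda)$ is an integer, we may add a multiple of $\lambda_0$ to make it zero.
\end{proof}

\subsection{A winding number argument}

Consider $x=pcw$, with $p\in P$ and $c\in C$. Then $x^r=p'c'$, where
\[p'=p\,(wpw^{-1})\cdots(w^{r-1}pw^{1-r})\in P,\qquad c'=(cw)^r,\]
and $c'$ centralises $P$. The $r$ components of $p'$ in $PSL(2,\R)$ are the cyclic products of the components of $p$. They are therefore conjugate to one another, and we denote the first by $h(x)$.

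\begin{lemma}\label{wind}
Let $x=pcw$ be as above.
\begin{enumerate}
\item[(i)] Suppose that $h(x)$ is a rotation through an angle $\theta\in(0,2\pi)$ outside a finite set which depends only on $c$. Then $x$ is strictly elliptic, and its fixed point lies in the polydisc.
\item[(ii)] For any $x$, there is $s\in\R$ such that $x\exp(s\zeta)$ is strictly elliptic.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h(x)$ is a rotation through $\theta$, then $x^r$ is conjugate under $P$ to $\exp(\theta\zeta_P)\,\epsilon c'$, with $\epsilon$ in the finite centre of $P$. This element lies in $H$. Its eigenvalues have the form $e^{i\theta}\mu$ on $\m_1^+$ and $e^{i\theta/2}\mu$ on $\m^+_{1/2}$, where $\mu$ is an eigenvalue of $\epsilon c'$. This proves (i).

For (ii), note that
\[x_s:=x\exp(s\zeta)=\big(p\exp(s\zeta_P)\big)\big(c\exp(s\zeta_C)\big)w.\]
Hence $h(x_s)$ is an alternating product of $r$ fixed elements and $r$ copies of the rotation through $s$. For $s\in[0,2\pi]$ it describes a loop of degree $r$ in $PSL(2,\R)$. The set consisting of the identity and the parabolic and hyperbolic elements is contractible, being the homeomorphic image of a cone under $\exp$. So on some open interval $h(x_s)$ is a rotation through an angle $\theta(s)\in(0,2\pi)$.

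The logarithmic derivative of $h(x_s)$ is a sum of generators of positive rotations about points of the disc. Each summand contributes to $\theta'(s)$ the hyperbolic cosine of the distance from its centre to the fixed point of $h(x_s)$. Thus $\theta$ is strictly increasing. In passing from $x$ to $x_s$, the element $c'$ is multiplied by $\exp(rs\zeta_C)$. The eigenvalues considered above therefore become
\[e^{i\theta(s)}\mu\qquad\text{and}\qquad e^{i(\theta(s)+rs)/2}\mu,\]
with $\mu$ in a finite set independent of $s$. For all but finitely many $s$ in the interval, none of them equals $1$.
\end{proof}

\subsection{The direct image construction}

Let $\chi:\pi\to\Z$ send $a$ to $1$ and the other generators to $0$. Its reduction modulo $r$ defines a cyclic cover $\Sigma'\to\Sigma$, with fundamental group $\pi'$ and genus $g'$ given by
\[2g'-2=r(2g-2).\]
The element $a^r\in\pi'$ is represented by a simple closed curve on $\Sigma'$. It is non-separating, since a lift of $b$ meets it once.

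\begin{proposition}\label{model}
Suppose that $\tau(d)\in\Z$ and $|\tau(d)|<r(2g-2)$. Then there is $\rho_0\in R_d$ such that:
\begin{enumerate}
\item[(a)] $\rho_0(\gamma)\in PCw^{\chi(\gamma)}$ for all $\gamma\in\pi$, and $\pi'$ acts on the first disc with Euler number $\tau(d)$;
\item[(b)] $\rho_0(a)$ is a strictly elliptic element of $H$;
\item[(c)] the centraliser of $\rho_0$ in $\g$ is $\R\zeta_C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\lambda$ as in Lemma \ref{integral}, so that $\sum e_j=\tau(d)$ in \eqref{lambda}. There is a homomorphism $(\widetilde P\times\widetilde C)\rtimes\Z\to\widetilde G$ from the universal covers, in which $1\in\Z$ maps to a lift of $w$. We shall solve the surface relation separately in $\widetilde P\rtimes\Z$ and in $\widetilde C\rtimes\Z$, with $\Z$-component $\chi$ in both cases.

\emph{The component in $P$.} Since $|\tau(d)|<2g'-2$, there is a non-elementary representation $\rho':\pi'\to PSL(2,\R)$ of Euler number $\tau(d)$ for which $\rho'(a^r)$ is elliptic \cite[\S6]{MW}. By Lemma \ref{generic} for $\Sigma'$, we may deform it so that the angle of $\rho'(a^r)$ avoids the finite set of Lemma \ref{wind}(i) for $c=1$.

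We may also arrange that the elements $\rho'(a^jb_2a^{-j})$, for $0\le j<r$, have distinct squared traces. Indeed, these curves lie on disjoint handles of $\Sigma'$. A complex representation can take arbitrary values on them, with its topological type carried by a lift of the third handle. Hence distinctness is a non-empty Zariski open condition.

The $r$ representations $\gamma\mapsto\rho'(a^j\gamma a^{-j})$ are now Zariski dense and pairwise non-conjugate in $PSL(2,\C)$. By Goursat's lemma their product is Zariski dense in $PSL(2,\R)^r$. This product is the restriction to $\pi'$ of the first factor of the induced representation
\[\pi\longrightarrow PSL(2,\R)^r\rtimes\Z,\]
whose second factor is $\chi$. Lift the images of the generators to $\widetilde P\rtimes\Z$. The product of commutators is a central element $\exp(2\pi\sum e'_j\zeta_j)$ of $\widetilde P$. By Shapiro's lemma, $\sum e_j'$ is the Euler number of $\rho'$. Multiplying the lift of $b$ by a central element $z$ of $\widetilde P$ changes the product by $wzw^{-1}z^{-1}$. Since $\sum e'_j=\sum e_j$, we can thus arrange that $e_j'=e_j$ for all $j$.

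\emph{The component in $C$.} Write $\widetilde C=L\times\mathfrak z$, with $L$ compact semisimple, and $\exp\lambda_C=y\exp\lambda_{\mathfrak z}$. The vector $\lambda_{\mathfrak z}$ is orthogonal to $\zeta_C$. By \eqref{centre}, it equals $\Ad w(\nu)-\nu$ for some $\nu\in\mathfrak z$. Send $a$ to $w$ and $b$ to $\exp\nu$. Send $a_2,b_2,a_3,b_3$ to elements of $L$ as in \eqref{goto}, and the remaining generators to $1$. The product of commutators is $\exp\lambda_C$.

Together these give a representation $\rho_0$ of type $\exp\lambda=d$ which satisfies (a). We have $\rho_0(a)\in Pw$, and $h(\rho_0(a))$ is conjugate to $\rho'(a^r)$. By Lemma \ref{wind}(i), condition (b) holds after conjugating by an element of $P$.

Finally, the Lie algebra of the real Zariski closure of $\Ad\rho_0(\pi')$ lies in $\bigoplus\mathfrak s_j\oplus\mathfrak c$ and projects onto $\bigoplus\mathfrak s_j$. As $\mathfrak c$ is compact, it contains $\bigoplus\mathfrak s_j$. A vector fixed by $\rho_0$ therefore lies in $\mathfrak c$. It is fixed by a dense subgroup of $L$ and by $w$, and so lies in $\mathfrak z^w=\R\zeta_C$. Conversely, $\rho_0$ fixes $\zeta_C$.
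\end{proof}

In tube type $\rho_0$ is smooth. In the other cases it has to be deformed.

\begin{proposition}\label{flex}
The representation $\rho_0$ is a limit of smooth points of $R_d$.
\end{proposition}

\begin{proof}
Assume that $\zeta_C\ne0$. The cokernel of the differential of the relator map $\widetilde G^{2g}\to\widetilde G$ is dual to the centraliser $\R\zeta_C$. Near $\rho_0$, the space $R_d$ is therefore the zero set of one analytic function on a manifold with tangent space $Z^1(\pi,\g)$. This function has a critical point at $\rho_0$, and by \cite{Go85} its Hessian is a non-zero multiple of
\[Q(u)=B(\zeta_C,[u\cup u])[\Sigma].\]

On the summand $H^1(\pi,\mathfrak n)$, the form $Q$ is a non-zero multiple of the Hermitian intersection form. The local system $\mathfrak n$ is the direct image of the local system $\mathcal V=\C_1^2\otimes N_1$ on $\Sigma'$. Let $n=\dim N_1$. Then $\mathcal V$ has a flat Hermitian form of signature $(n,n)$. An equivariant map to the first disc splits it into a positive and a negative subbundle, whose degrees differ by $\pm n\tau(d)$ by Proposition \ref{model}(a).

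The signature theorem for flat Hermitian bundles \cite{Lu,Me} states that the signature of $H^1(\Sigma',\mathcal V)$ is, up to sign, twice this difference. On the other hand,
\[\dim H^1(\Sigma',\mathcal V)\ge2n(2g'-2)>2n|\tau(d)|.\]
As the intersection form is non-degenerate, $Q$ is indefinite.

Hence there is $u$ with $Q(u)=0$ and $dQ_u\ne0$. By the implicit function theorem, there is a path in $R_d$ leaving $\rho_0$ in the direction $u$, along which the differential of the defining function is non-zero. At these points the relator map is a submersion, and so the centraliser is zero.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $G$ be of Hermitian type. If $\tau(d)$ is an integer and $|\tau(d)|<r(2g-2)$, then $\X_d$ contains an ergodic open set.
\end{theorem}

\begin{proof}
Take $\rho_0$ as in Proposition \ref{model}, and put $k_i=1-\chi(\beta_i)$. Then $\rho_0(\beta_ia^{k_i})\in PCw$. By Lemma \ref{wind}(ii), there are $s_i\in\R$ such that the elements $\rho_0(\beta_ia^{k_i})\exp(s_i\zeta)$ are strictly elliptic.

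For $\rho$ near $\rho_0$, the element $\rho(a)$ is strictly elliptic, with fixed point $kH$ near the base point. Put $\zeta_\rho=\Ad k(\zeta)$. This depends continuously on $\rho$, and so the elements
\[\rho(\beta_i)\cdot\rho(a)^{k_i}\exp(s_i\zeta_\rho),\qquad1\le i\le N,\]
are strictly elliptic on a neighbourhood of $\rho_0$. By Proposition \ref{flex} and Lemma \ref{generic}(i), this neighbourhood contains a point $\rho\in\mathcal W$. Now $T_{\rho(a)}$ is a maximal torus of $kHk^{-1}$. It contains $\rho(a)$, and it contains the central circle $\exp(\R\zeta_\rho)$. Thus $\rho$ satisfies the hypotheses of Theorem \ref{crit}.
\end{proof}

\section{The elliptic locus for $Sp(4,\R)$}\label{s:sp4}

In the previous section we only twisted by one circle of the torus, and we used the special form of the holonomies. For $Sp(4,\R)$, using the whole torus removes the need for any special form.

\begin{proposition}\label{coset}
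Let $T$ be a compact maximal torus of $Sp(4,\R)$. Then every coset $xT$ contains a regular elliptic element.
\end{proposition}

\begin{proof}
We may take $T=SO(2)\times SO(2)\subset SL(2,\R)\times SL(2,\R)$, with angles $\theta_1,\theta_2$. For $t\in T$ one has
\[\operatorname{tr}(xt)=A_1\cos(\theta_1+\phi_1)+A_2\cos(\theta_2+\phi_2),\]
where, after relabelling, $A_1\ge A_2\ge0$. Let $\theta_2$ run over $[0,2\pi]$ and put
\[\theta_1=-\phi_1+\arccos\Big(-\frac{A_2}{A_1}\cos(\theta_2+\phi_2)\Big),\]
or $\theta_1=0$ if $A_1=0$. We obtain a loop in $xT$ which generates $\pi_1(Sp(4,\R))$ and consists of matrices of trace zero. Their characteristic polynomials have the form $X^4+cX^2+1$, with $c$ real.

There is a continuous map $Sp(4,\R)\to U(1)$ which induces an isomorphism on $\pi_1$, and whose value on a matrix is, up to sign, a product of eigenvalues of modulus one \cite[Theorem 3.1]{SZ}. Suppose that $|c|\ge2$ along the whole loop. Then all eigenvalues of modulus one lie in $\{\pm1,\pm i\}$, so this map is constant on the loop. This is a contradiction. Hence $|c|<2$ at some point, where the matrix has four distinct eigenvalues of modulus one.
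\end{proof}

\begin{theorem}\label{sp4}
Let $G=Sp(4,\R)$ or $SO_0(2,3)$, and let $d$ be non-maximal. The set of points of $\X_d$ which send some non-separating simple closed curve to an elliptic element is, up to measure zero, a non-empty finite union of ergodic open sets.
\end{theorem}

\begin{proof}
Let $\mathcal O$ be the set of $\rho\in R_d\cap\mathcal W$ for which $\rho(a)$ is elliptic. It is open, and it is non-empty by the proof of Theorem \ref{main}. Being semi-algebraic, it has finitely many connected components.

By Proposition \ref{coset}, after lifting to $Sp(4,\R)$ if necessary, every point of $\mathcal O$ satisfies the hypotheses of Theorem \ref{crit}. An invariant function is therefore constant almost everywhere on the image in $\X_d$ of each component of $\mathcal O$. So the $\Gamma$-orbit of each such image is an ergodic open set. These sets cover the locus in the statement up to measure zero, by Lemma \ref{generic}(i) and the transitivity of $\Gamma$ on non-separating curves.
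\end{proof}

\begin{remark}\label{su21}
Proposition \ref{coset} fails for $SU(2,1)$. The product $x$ of a translation along the first coordinate axis with an element exchanging the two positive coordinates has diagonal entries $0,0,\cosh\ell$. If $\cosh\ell>3$, then $|\operatorname{tr}(xt)|>3$ for every diagonal $t$, and no such element is elliptic.
\end{remark}

\section{Applications}\label{s:appl}

We first combine Theorem \ref{main} with the known properness results, and then return to spectral data.

\begin{corollary}\label{dich}
Let $G$ be Hermitian, and either of tube type or with $G^c$ simply connected. For $d\in\pi_1(G)$ satisfying the Milnor--Wood inequality, the following are equivalent:
\begin{enumerate}
\item[(i)] $|\tau(d)|<r(2g-2)$;
\item[(ii)] $\X_d$ contains an ergodic open set;
\item[(iii)] the action of $\Gamma$ on $\X_d$ is not proper.
\end{enumerate}
\end{corollary}

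\begin{proof}
Theorem \ref{main} shows that (i) implies (ii). A proper action of a discrete group on a manifold of positive dimension has no ergodic open set, so (ii) implies (iii). Suppose now that $d$ is maximal. In tube type the action is proper by \cite[Corollary 1.5]{HS}. Otherwise every representation of type $d$ preserves a maximal subdomain of tube type \cite{BIW}. It then centralises a conjugate of $\zeta_C$, and $\X_d$ is empty.
\end{proof}

Fix a complex structure on $\Sigma$. Non-abelian Hodge theory \cite{GGM} identifies $\X_d$ with an open subset of the moduli space of $G$-Higgs bundles. Under this identification, the $\Gamma$-orbit of a Higgs bundle consists of its isomonodromic transports around loops in the moduli space of curves.

A $U(p,p)$-Higgs bundle $(V\oplus W,\Phi)$ determines a $PU(p,p)$-Higgs bundle with Toledo invariant $\deg V-\deg W$. When its spectral curve is smooth, the divisor $D$ of \cite[Chapter 6]{Sc} has degree
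\[\tilde m=\deg W-\deg V+2p(g-1),\qquad0\le\tilde m\le4p(g-1).\]

\begin{corollary}
Fix $\deg V$ and $\deg W$, and let $d\in\pi_1(PU(p,p))$ be the corresponding type. If $\tilde m=0$ or $\tilde m=4p(g-1)$, then isomonodromic orbits in $\X_d$ are closed and discrete. For every other value of $\tilde m$, there is a non-empty open set $U$ of $PU(p,p)$-Higgs bundles of type $d$ such that:
\begin{enumerate}
\item[(a)] almost every point of $U$ has an orbit which is dense in $U$;
\item[(b)] every measurable function of the spectral data which is invariant under isomonodromy is constant almost everywhere on $U$.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $PU(p,p)$ is of tube type and has real rank $p$, so Corollary \ref{dich} applies. Take for $U$ an ergodic open set; then (b) is immediate. The orbit of each member of a countable basis of open subsets of $U$ has full measure, which gives (a).
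\end{proof}

Thus a single point in the divisor $D$ is enough to produce an open set on which the spectral data carry no isomonodromic invariant.

\section{Further questions}\label{s:further}

Our results leave the following cases open.

\begin{itemize}
\item \emph{Fractional Toledo invariants.} These occur for $PU(p,q)$ with $p\ne q$, and for the other groups not of tube type whose complexification is not simply connected. Lemma \ref{integral} fails for them, and our construction says nothing.

\item \emph{Genus two.} Proposition \ref{span} uses a Zariski dense representation of a surface group of genus $g-1$, so a different argument is needed when $g=2$.

\item \emph{The number of ergodic components.} We do not know whether the finite union in Theorem \ref{sp4} reduces to one set, as it does for $PSL(2,\R)$. Nor do we know whether the sets in Theorem \ref{main} are unique.

\item \emph{The rest of the elliptic locus.} Remark \ref{su21} shows that the proof of Theorem \ref{sp4} does not extend to $SU(2,1)$. It would be interesting to know for which groups its conclusion holds.
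\end{itemize}

\end{document}
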